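# Non-abelian Lubin–Tate theory beyond elliptic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dat showed that the cohomology complex of the Lubin–Tate tower realizes the local Langlands correspondence $\pi\mapsto\sigma(\pi)$ for the elliptic representations of $GL_d$, and asked which spaces could account for the others. We show that one space accounts for all of them: the moduli space of local Drinfeld shtukas with one zero and one pole. We identify its middle cohomology with the algebra of operators generated by the Hecke algebra and the Weil group on the sum of all the $\pi^\vee\otimes\sigma(\pi)$. We then compute the $\pi$-part of this cohomology for every irreducible $\pi$. It is finite dimensional and determines $\sigma(\pi)$, monodromy included. The results are unconditional and hold over every non-archimedean local field.

## 1. Introduction

### 1.1. Some history

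Let $K$ be a non-archimedean local field with Weil group $W$ and residue field of cardinality $q$. Fix a prime $\ell\nmid q$, put $\Lambda=\overline{\mathbb Q}_\ell$, and choose $q^{1/2}\in\Lambda$. Write $G_n=GL_n(K)$ and $G=G_d$. The local Langlands correspondence [LRS], [HT], [He] attaches to an irreducible smooth representation $\pi$ of $G$ a continuous Frobenius-semisimple representation $\sigma(\pi)$ of $W$ of dimension $d$. Its semisimplification only records the cuspidal support of $\pi$. Representations with the same support are told apart by the monodromy operator $N$.

Non-abelian Lubin–Tate theory looks for $\sigma(\pi)$ in the cohomology of local moduli spaces. For supercuspidal $\pi$, it was found in the Lubin–Tate tower $\mathcal M_d$ by Boyer [Bo1] and Harris–Taylor [HT]. Boyer [Bo2] then computed the rest of the cohomology, on which $N$ acts by zero. Dat recovered the monodromy in the derived category. His main theorem [Da, Théorème A] reads

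$$\mathcal H^*\,R\mathrm{Hom}_G\big(R\Gamma_c(\mathcal M_d,\Lambda),\pi\big)\simeq LJ(\pi)\otimes\sigma(\pi)\big(\tfrac{d-1}{2}\big).$$

The Jacquet–Langlands transfer $LJ(\pi)$ vanishes unless $\pi$ is *elliptic*, that is, has the cuspidal support of a discrete series. In the discussion following the theorem, Dat asks which spaces could realize the correspondence for the remaining representations.

The theory has since been extended to all spaces of local shtukas. Fargues and Scholze [FS] obtain from them the semisimplification of $\sigma(\pi)$ for every $\pi$. The computations of [HKW], [Ng] and [Zo] give finer information, but they either disregard the Weil action or concern parameters without monodromy. Hansen and Mann [HM] prove the categorical local Langlands conjecture for $GL_d$ over $p$-adic fields, assuming a compatibility with Eisenstein series. That conjecture translates the cohomology studied below into an algebra of endomorphisms of coherent sheaves. We do not know of a computation of this algebra, and we make no use of the conjecture.

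### 1.2. This article

We remove the restriction to elliptic representations. Let $\mathrm{Sht}$ be the moduli space of diagrams

$$\mathcal O^d\hookrightarrow\mathcal E\hookleftarrow\mathcal O^d$$

of vector bundles on the Fargues–Fontaine curve of $K$, where each injection has a cokernel of length one. This is the local analogue of Drinfeld's space of shtukas. It has dimension $2d-2$ over its two legs, and its Newton strata are built from Lubin–Tate towers of heights $1,\dots,d$. Each injection provides an action of $G\times W$ on

$$\mathbb H:=H^{2d-2}_c(\mathrm{Sht},\Lambda),$$

and we twist both Weil actions by $(\frac{d-1}2)$. For irreducible $\pi$, define the representation of $W\times W$

$$\mathcal A(\pi):=\big(\mathbb H\otimes(\pi\boxtimes\pi^\vee)\big)_{G\times G}.$$

Its dual is $\mathrm{Hom}_{G\times G}(\mathbb H,\pi^\vee\boxtimes\pi)$. The superscript $\mathrm{Fss}$ denotes Frobenius-semisimplification, which keeps the monodromy.

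**Theorem A.** *Let $\pi$ be any irreducible smooth representation of $G$. Write $\sigma(\pi)=\sigma_1\oplus\dots\oplus\sigma_n$ with $\sigma_a$ indecomposable, and let $g_a$ be the dimension of the irreducible constituents of $\sigma_a$.*

1. *The space $\mathcal A(\pi)$ is finite dimensional, and as a representation of the first copy of $W$,*
$$\mathcal A(\pi)^{\mathrm{Fss}}\simeq\bigoplus_{a=1}^n\big(\sigma_a\oplus N\sigma_a\oplus N^2\sigma_a\oplus\cdots\big)^{\oplus g_a}.$$
2. *Its irreducible constituents under $W\times W$ are of the form $\tau(k)\boxtimes\tau^\vee$ with $k\ge0$. The multiplicity of $\tau(k)\boxtimes\tau^\vee$ is that of $\tau(k)$ in $N^k\sigma(\pi)$.*
3. *Suppose that any two segments of $\pi$ are nested or disjoint. This holds if $\pi$ is elliptic, generic or unramified. Then*
$$\bigoplus_{\tau\in\mathrm{Irr}(W)}\mathrm{Hom}_{1\times W}\big(\tau^\vee,\mathcal A(\pi)^{\mathrm{Fss}}\big)\simeq\sigma(\pi).$$

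By (1) and Krull–Schmidt, $\bigoplus_a\sigma_a^{\oplus g_a}$ is the unique representation $Z$ such that $\mathcal A(\pi)^{\mathrm{Fss}}\simeq Z\oplus N\mathcal A(\pi)^{\mathrm{Fss}}$. Thus **$\mathcal A(\pi)$ determines $\sigma(\pi)$ for every $\pi$**.

Theorem A comes with a complete description of $\mathbb H$. Let $\mathcal H(G)$ be the Hecke algebra of $G$.

**Theorem B.** *The space $\mathbb H$ is naturally an algebra, and there is a $(G\times W)^2$-equivariant surjective homomorphism*
$$\mathcal H(G)\otimes\Lambda[W]\longrightarrow\mathbb H.$$
*Its kernel is the common annihilator of the representations $\pi^\vee\otimes\sigma(\pi)$, for $\pi$ irreducible.*

The map is given by translates of the diagonal class, which is the creation operator of V. Lafforgue [La]. Its kernel contains the Eichler–Shimura relation of [Ko], together with further relations involving the powers of $N$.

The proofs use the local Langlands correspondence and the theorems of Boyer and Dat, and do not reprove them. We do not compute the cohomology above the middle degree. One might also wish for a single complex of representations of $G$ whose derived $\pi$-part is exactly $\sigma(\pi)$ for all $\pi$. Proposition 5.2.1 shows that no such complex exists under the natural finiteness condition.

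Here is the strategy. At finite level, $\mathbb H$ is the endomorphism algebra of $TP$, where $P$ is a projective representation and $T$ is a Hecke operator on the stack of vector bundles.

- The Newton stratification and Boyer's theorem split this algebra into pieces $\mathbb E_s$. The piece $\mathbb E_s$ is torsion-free over the variety of cuspidal supports with a marked segment of length $s$.
- Dat's theorem allows us to evaluate $\mathbb E_s$ on representations induced from a discrete series of length at least $s$, in such a way that $N^{s-1}$ evaluates to $1$. This determines the Whittaker part of $\mathbb E_s$.
- A descending induction on multisegments passes from the Whittaker part to all of $\mathbb E_s$. It works because the relevant intertwining operators have only simple poles.

The last step is modelled on the affine cellular structures of [KLM] and on the use of Whittaker lattices in [EH].

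Part 2 contains the representation theory and Part 3 the geometry. The theorems are proved in Part 4. Part 5 gives examples and the impossibility statement.

## 2. Segments and standard modules

### 2.1. The classification

**2.1.1.** *Notation.* Uniformizers correspond to geometric Frobenius elements, and $(1)$ is the twist by $|\cdot|$. Parabolic induction $\times$ and the Jacquet functors $r_M$ are normalized and taken along upper triangular parabolic subgroups.

We identify supercuspidal representations with irreducible representations $\tau$ of $W$. The *line* of $\tau$ is $\tau(\mathbb Z)$. A *segment* of length $s$ is a set $\Delta=\{\tau,\dots,\tau(s-1)\}$, with *bottom* $\tau$ and *top* $\tau(s-1)$. It defines a discrete series $\delta(\Delta)$, whose parameter is indecomposable with cosocle the bottom and socle the top. Two segments are *linked* if their union is a segment different from both.

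By the geometric lemma and [Ze, 9.5], $r_M(\delta(\Delta_1)\times\dots\times\delta(\Delta_n))$ has a filtration indexed by *cuttings*. A cutting divides each segment into consecutive, possibly empty, pieces and assigns them to the successive blocks of $M$, top piece first. On each block, the corresponding term is the product of the discrete series of the pieces received.

**2.1.2.** *Multisegments.* We order a multisegment $m=(\Delta_1,\dots,\Delta_n)$ line by line. On a line we order by decreasing top, and for equal tops by increasing length. Put $\delta_a=\delta(\Delta_a)$ and

$$\bar S_m=\delta_1\times\dots\times\delta_n,\qquad \bar C_m=\delta_n\times\dots\times\delta_1.$$

The order of the lines does not affect these representations. Let $\pi_m$ be the irreducible representation with parameter $\bigoplus_a\sigma(\delta_a)$. Write $m\preceq m'$ if $m'$ is obtained from $m$ by repeatedly replacing two linked segments by their union and their intersection.

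**Fact 2.1.3** ([Ze], [Ro], [JS]). *Let $\pi_{\rm gen}$ be the unique generic irreducible representation with the cuspidal support of $m$.*

1. *$\bar S_m$ has cosocle $\pi_m$ and socle $\pi_{\rm gen}$, while $\bar C_m$ has socle $\pi_m$ and cosocle $\pi_{\rm gen}$. These constituents have multiplicity one.*
2. *Every constituent of $\bar S_m$ is a $\pi_{m'}$ with $m'\succeq m$. The representation $\bar S_m$ is irreducible if no two segments are linked. It has length two if $m$ consists of two linked segments.*

### 2.2. Lattices in standard families

**2.2.1.** *Completed blocks.* Fix a Bernstein block of $G$, with centre $\mathfrak Z$, and a finitely generated projective generator $P$ of it. The algebra $A=\mathrm{End}_G(P)$ is finite and torsion-free over $\mathfrak Z$ [Be]. We identify a representation $V$ of the block with the right $A$-module $\mathrm{Hom}_G(P,V)$. Dimensions and linear endomorphisms of $V$ refer to this module, and *operators are written on the right*.

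Fix a maximal ideal $\mathfrak m\subset\mathfrak Z$, that is, a cuspidal support. Hats denote $\mathfrak m$-adic completions, and multisegments are taken with this support. The $\pi_m$ are the simple $\hat A$-modules. Choose primitive idempotents $e_m\in\hat A$ with $\pi_me_m\ne0$, and write $e$ for the one attached to $\pi_{\rm gen}$.

Let $R_m=\Lambda[[t_1,\dots,t_n]]$, with fraction field $L_m$, and let $\tilde\delta_a=\delta_a\otimes\exp(t_a\,\mathrm{val}\circ\det)$. The $\hat A$-modules

$$S_m=\tilde\delta_1\times\dots\times\tilde\delta_n,\qquad C_m=\tilde\delta_n\times\dots\times\tilde\delta_1$$

are finite free over $R_m$. Their $e$-parts and $e_m$-parts have rank one. The module $V_m=S_m\otimes L_m$ is absolutely irreducible, and its isomorphism class does not depend on the order of the factors.

Let $\mathfrak S_m$ be the group of permutations $w$ with $\Delta_{w(a)}=\Delta_a$ for all $a$. It acts on $L_m$ and preserves the kernel of the surjection $\hat A\otimes_{\hat{\mathfrak Z}}L_m\to\mathrm{End}(V_m)$. It therefore acts semilinearly on $\mathrm{End}(V_m)$, fixing the image of $\hat A$. Finally, put

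$$c_m=\prod_{a<b,\ \Delta_a,\Delta_b\text{ linked}}(t_a-t_b).$$

**Lemma 2.2.2.** *There is an embedding $C_m\subset S_m$ such that $C_me=S_me$ and $c_mS_m\subset C_m$.*

*Proof.* Suppose first that $n=2$. After a twist we may take $t_2=0$ and work over $\Lambda[[t]]$, with $t=t_1$. Choose intertwining maps $\iota:C_m\to S_m$ and $\jmath:S_m\to C_m$ that are nonzero modulo $t$. If the segments are not linked, both are isomorphisms.

If they are linked, the reductions of $\iota$ and $\jmath$ have images $\pi_{\rm gen}$ and $\pi_m$ respectively. So $\iota$ is bijective on $e$-parts. We claim that the scalar $\iota\jmath$ has a simple zero.

For two segments of length one, the block is governed by the affine Hecke algebra of $GL_2$ with some parameter $q^f$ [BK]. For principal series with parameters $z_1\neq z_2$, the two standard intertwining operators are regular. Their composite is a unit times $(q^fz_1-z_2)(q^fz_2-z_1)$, which proves the claim in this case.

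In general, number the line by integers, so that $\Delta_1=[a,a']$ and $\Delta_2=[b,b']$ with $b<a\le b'+1\le a'$. Let $\mathsf r$ be the component of the Jacquet functor whose successive blocks have cuspidal supports

$$[b'+2,a'],\qquad[b',b'+1],\qquad[b,b'-1],\qquad[a,b'],$$

empty blocks being omitted. The last block does not contain $b$, so a segment with bottom $b$ must go entirely to the first three blocks. Hence only one cutting contributes to $\mathsf rS_m$ and to $\mathsf rC_m$. On the second block they are the two products of the twisted cuspidal $b'+1$ with the untwisted cuspidal $b'$. On the other blocks they are the same families of discrete series.

In particular $\mathsf r\bar S_m$ has length two. The same argument shows that $\mathsf r\pi_{\rm gen}$ is irreducible, since $\pi_{\rm gen}=\delta([b,a'])\times\delta([a,b'])$. So $\mathsf r$ kills neither $\pi_{\rm gen}$ nor $\pi_m$, and $\mathsf r\iota$, $\mathsf r\jmath$ remain nonzero modulo $t$. The claim now follows from the case of length one.

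For arbitrary $n$, pass from $C_m$ to $S_m$ by exchanging adjacent factors, each pair once, and compose the maps induced by the $\iota$. Modulo the maximal ideal, each of these maps has a cokernel without generic constituent, by heredity of Whittaker models. So the composite is bijective on $e$-parts. The maps $\jmath$ give a map in the other direction, and the product of the two is $c_m$ times a unit. $\square$

### 2.3. A criterion for an operator to come from the Hecke algebra

**Lemma 2.3.1.** *Let $M$ be a standard Levi subgroup. Let $\mathfrak n$ be a maximal ideal of its Bernstein centre lying in the support of $r_M\pi_m$, and let $\hat{\mathfrak Z}_{\mathfrak n}$ be the completion at $\mathfrak n$. There is a $\Lambda$-linear map $\gamma:\hat{\mathfrak Z}_{\mathfrak n}\to e_m\hat Ae_m$ with the following properties.*

1. *$\gamma(y)$ acts on $\pi_m$ as $(y\bmod\mathfrak n)\,e_m$.*
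2. *Let $m'$ be any multisegment. If $y\in\hat{\mathfrak Z}_{\mathfrak n}\otimes_\Lambda L_{m'}$ acts on the $\mathfrak n$-component of $r_MV_{m'}$ by a scalar $\alpha$, then $\gamma(y)$ acts on $V_{m'}$ as $\alpha e_m$.*

*Proof.* Let $P_M$ be a finitely generated projective generator of the block of $\mathfrak n$. By second adjointness [Bu], the $\mathfrak n$-component of $V\mapsto\mathrm{Hom}_M(P_M,r_MV)$ is represented by a finitely generated projective $\hat A$-module $\mathcal Q$, on which $\hat{\mathfrak Z}_{\mathfrak n}$ acts. Choose a nonzero map $\mathcal Q\to\pi_m$ killed by $\mathfrak n$. It lifts to a surjection $u:\mathcal Q\to e_m\hat A$, which has a section $v$. Put $\gamma(y)=u\,y\,v\in\mathrm{End}(e_m\hat A)=e_m\hat Ae_m$. This element acts on $Ve_m=\mathrm{Hom}(e_m\hat A,V)$ by $\varphi\mapsto(\varphi u)yv$, which gives both properties. $\square$

**Lemma 2.3.2.** *For every $\alpha\in R_m^{\mathfrak S_m}$, some element of $e_m\hat Ae_m$ acts on $V_m$ as $\alpha e_m$.*

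*Proof.* Group the equal segments in $\bar C_m$. This writes $\bar C_m$ as induced from $\boxtimes_\Delta\,\delta(\Delta)^{\times n_\Delta}$ on a Levi subgroup $M$. Let $\mathfrak n$ be the cuspidal support of this representation. It lies in the support of $r_M\pi_m$ by Frobenius reciprocity.

Only one cutting contributes to the $\mathfrak n$-component of $r_MC_m$. Indeed, the first block on a line has support $n_\Delta\Delta$, where $\Delta$ is the longest of the segments with lowest top. A piece sent to this block is a top piece, so it has the same top as $\Delta$. There must be $n_\Delta$ such pieces, each equal to $\Delta$. They are therefore the $n_\Delta$ copies of $\Delta$, and one continues by induction.

Thus $\hat{\mathfrak Z}_{\mathfrak n}$ acts on this component by scalars. It is a completed tensor product of rings of symmetric power series in $n_\Delta$ variables, one ring for each element of each $\Delta$. The scalars are obtained by evaluating at the $t_a$ with $\Delta_a=\Delta$. Every element of $R_m^{\mathfrak S_m}$ arises in this way, and Lemma 2.3.1 applies. $\square$

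**Proposition 2.3.3.** *Let $\theta\in\mathrm{End}(V_m)$ be invariant under $\mathfrak S_m$. Suppose that $ea\theta a'e\in c_mR_m\,e$ for all $a,a'\in\hat A$. Then $\theta$ is the image of an element of $\hat Ae_m\hat A$.*

*Proof.* We drop the index $m$ from $R,S,C,c$, embed $C$ in $S$ by Lemma 2.2.2, and write $*$ for $R$-duals. Fact 2.1.3 and Nakayama's lemma give

$$C=Ce\hat A,\qquad S^*=\hat AeS^*,\qquad S=Se_m\hat A,\qquad C^*=\hat Ae_mC^*.$$

The second equality says that $v\in V_m$ lies in $S$ as soon as $va'e\in Se$ for all $a'$. Since $Ce=Se$, the first equality and the hypothesis then give $C\theta\subset cS$.

Write $Ce_m=c'Se_m$. Since $cS\subset C$, the element $c'$ divides $c$. The operator $e_m$ generates $e_mC^*\otimes_Rc'Se_m$. By the last two equalities, the $R$-span of the image of $\hat Ae_m\hat A$ is therefore $C^*\otimes_Rc'S=\mathrm{Hom}_R(C,c'S)$, which contains $\theta$.

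Write $\theta=\sum\alpha_i\,a_ie_ma_i'$ with $\alpha_i\in R$. Averaging over $\mathfrak S_m$, we may take the $\alpha_i$ invariant. Lemma 2.3.2 concludes the proof. $\square$

## 3. The moduli spaces

### 3.1. Shtukas and the Hecke functor

We use the categories $D_{\rm lis}(-,\Lambda)$ of [FS, VII]. We also use the left adjoint $f_\natural$ of pullback on solid sheaves, which satisfies base change and the projection formula [FS, VII.3].

Injections $\mathcal O^d\hookrightarrow\mathcal E$ with cokernel of length one form a projective space $\mathbb P^{d-1}$ over the space $\mathrm{Div}^1$ of legs. Remembering $\mathcal E$ gives a map

$$\beta:[\mathbb P^{d-1}/G]\to\mathrm{Bun}_d\times\mathrm{Div}^1.$$

For $V\in D(G)$, put $TV=\beta_\natural V[1-d](\frac{1-d}2)$. This is the minuscule Hecke operator applied to the extension by zero of $V$. By [FS, IX.1–IX.2], $TV$ is an object of $D_{\rm lis}(\mathrm{Bun}_d,\Lambda)$ with a continuous action of $W$, and it is compact if $V$ is. The functor $T$ has a right adjoint $T'$, namely the dual Hecke operator followed by restriction to the trivial bundle.

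For a compact open subgroup $U\subset G$, let $P_U=C_c^\infty(G/U)$. Base change gives, as in [FS, IX.3],

$$R\mathrm{Hom}(TP_U,TP_U)=(T'TP_U)^U=R\Gamma_c(\mathrm{Sht},\Lambda)^{U\times U}[2d-2].$$

Hence

$$\mathbb H^{U\times U}=\mathrm{End}(TP_U).\tag{3.1.1}$$

This makes $\mathbb H$ an algebra. The first copy of $G\times W$ acts by composition on the left, and the second by composition on the right with the inverse. Functoriality of $T$ and the action of $W$ define the homomorphism of Theorem B.

### 3.2. Newton strata

**3.2.1.** *Notation.* The image of $\beta$ consists of the bundles $\mathcal O(1/h)\oplus\mathcal O^{d-h}$ with $1\le h\le d$. Let $D_h$ be the division algebra of invariant $1/h$. Sheaves on the $h$-th stratum are complexes of representations of $J_h=D_h^\times\times G_{d-h}$ [FS, VII.7].

Let $Q_h$ be the standard parabolic subgroup with Levi subgroup $M_h=G_h\times G_{d-h}$, and write $r_h=r_{M_h}$. Its modulus character $\mu_h=|\det|^{d-h}\boxtimes|\det|^{-h}$ is also viewed as a character of $J_h$.

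We write $i_h^*$ for restriction to the $h$-th stratum, tensored with $\mu_h^{-1/2}[d-h]$. We write $i_{h!}$ for extension by zero with the inverse normalization. These are the renormalized functors of [Ha, Def. 1.1.1]. The object $TV$ has a functorial finite filtration with graded pieces $i_{h!}i_h^*TV$, in which the open stratum $h=d$ gives the subobject.

Finally, put $\Gamma_h=R\Gamma_c(\mathcal M_h,\Lambda)[h-1](\frac{h-1}2)$, with the action of $G_h\times D_h^\times\times W$ of [Da]. Denote its cohomology groups by $\Gamma_h^k$.

The next lemma is a form of Boyer's trick [Bo1]; compare [HI]. We give the proof because we need the functor $\mathrm{CT}_h$.

**Lemma 3.2.2.** *Let $T_h$ denote the functor $T$ for $G_h$, applied to the first factor of $M_h$. There are a functor $\mathrm{CT}_h$ and natural $W$-equivariant isomorphisms*
$$\mathrm{CT}_h(TV)\simeq T_h(r_hV),\qquad i_h^*TV\simeq\Gamma_h\otimes^L_{G_h}r_hV.$$

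*Proof.* Let $\mathcal Y$ be the stack of extensions $0\to\mathcal E_1\to\mathcal E\to\mathcal E_2\to0$, where $\mathcal E_1$ has rank $h$ and degree $1$, and $\mathcal E_2$ is semistable of rank $d-h$ and slope $0$. It has projections

$$\mathsf p:\mathcal Y\to\mathrm{Bun}_d,\qquad\mathsf q:\mathcal Y\to\mathrm{Bun}_h\times[*/G_{d-h}].$$

Given such an extension and a modification $\mathcal O^d\hookrightarrow\mathcal E$, the composite $\mathcal O^d\to\mathcal E_2$ is a generically surjective map of semistable bundles of slope $0$. It therefore comes from a surjection of $K$-local systems. Its kernel $\mathcal E_0$ is semistable of slope $0$, the inclusion $\mathcal E_0\subset\mathcal E_1$ has colength one, and $\mathcal E$ is the pushout of $\mathcal O^d\leftarrow\mathcal E_0\to\mathcal E_1$. Thus the fibre product of $\beta$ and $\mathsf p$ is $[\mathbb P^{h-1}/Q_h]$.

The composite with $\mathsf q$ factors through $[\mathbb P^{h-1}/M_h]$, and $\natural$-pushforward to this stack takes coinvariants under the unipotent radical. Writing $\beta_h$ for the analogue of $\beta$ in rank $h$, we get

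$$\mathsf q_\natural\mathsf p^*\beta_\natural V\simeq\beta_{h\natural}\big(r_hV\otimes\mu_h^{1/2}\big).$$

The determinants of $\mathcal E_0$ and $\mathcal E_1$ differ by the divisor of the leg. By abelian Lubin–Tate theory, $\mu_h^{1/2}$ is therefore the pullback under $\beta_h$ of $\mathcal L(\frac{d-h}2)$, where $\mathcal L$ is the rank one local system that $\mu_h^{1/2}$ defines through the determinants on $\mathrm{Bun}_h\times[*/G_{d-h}]$. The functor $\mathrm{CT}_h=\mathcal L^{-1}\otimes\mathsf q_\natural\mathsf p^*[d-h]$ gives the first isomorphism.

Where $\mathcal E_1$ is semistable, the extension is the Harder–Narasimhan filtration, so $\mathsf p$ identifies this part of $\mathcal Y$ with the $h$-th stratum. Hence $\mathrm{CT}_h$ restricts there to $i_h^*$. The space of modifications $\mathcal O^h\hookrightarrow\mathcal O(1/h)$ is the Lubin–Tate tower at infinite level ([SW], [We]; see also [FS, IX.7]). This gives the second isomorphism. $\square$

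**Lemma 3.2.3.** *Let $P$ be finitely generated projective, and put $P^*=\mathrm{Hom}_G(P,C_c^\infty(G))$. For compact $\xi\in D(J_h)$ there is a natural isomorphism*
$$R\mathrm{Hom}(TP,i_{h!}\xi)\simeq\big(\Gamma_h\otimes^L_{G_h}r_hP^*\big)\otimes^L_{J_h}\xi.$$
*It is $W$-equivariant when $w$ acts on the left-hand side by precomposition with $w^{-1}$.*

*Proof.* Let $\mathsf a:\mathrm{Bun}_d\to*$ be the structure map. Adjunction, Poincaré duality for $\mathbb P^{d-1}\to\mathrm{Div}^1$ and the projection formula give an equivariant isomorphism

$$R\mathrm{Hom}(TP,B)\simeq\mathsf a_\natural(TP^*\otimes B).$$

For compact $B$, the right-hand side is $R\mathrm{Hom}(\mathbb D_{\rm BZ}B,TP^*)$, where $\mathbb D_{\rm BZ}$ is Bernstein–Zelevinsky duality. By [Ha, Prop. 1.1.4] and [HI], we have $\mathbb D_{\rm BZ}\,i_{h!}\xi\simeq i_{h\sharp}\xi^*$. Here $i_{h\sharp}$ is the left adjoint of $i_h^*$, and $\xi^*=R\mathrm{Hom}(\xi,C_c^\infty(J_h))$. For $B=i_{h!}\xi$ we obtain $i_h^*TP^*\otimes^L_{J_h}\xi$. Now apply Lemma 3.2.2. $\square$

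### 3.3. The theorems of Boyer and Dat

**Fact 3.3.1.** *Let $\rho$ be an irreducible representation of $D_h^\times$. Let $\delta$ be its Jacquet–Langlands transfer, with segment $\{\tau,\dots,\tau(s-1)\}$.*

1. *$\Gamma_h^k$ vanishes unless $0\le k<h$. At each finite level it is a finitely generated projective representation of $D_h^\times$.*
2. *(Boyer) $\Gamma_h^0\otimes_{D_h^\times}\rho\simeq\delta\otimes\tau^\vee$. More generally, $\Gamma_h^k\otimes_{D_h^\times}\rho$ is $\tau(k)^\vee$-isotypic for $k<s$, and zero for $k\ge s$.*
3. *(Dat) $\Gamma_h\otimes^L_{G_h}\delta\simeq\rho\otimes\sigma(\delta)$, placed in degree $0$.*

For (1) and (2), see [Da, §3.5 and Thm 4.1.2]. Assertion (3) is the dual of [Da, Théorème A] for $\delta^\vee$, the degree being computed in [Da, §4.4].

### 3.4. The action of the Weil group

**3.4.1.** Let $V$ be finitely generated projective, or a discrete series. By Lemma 3.2.2 and Fact 3.3.1, an open subgroup $I'$ of the inertia group $I$ acts unipotently on the stalks of $TV$, and hence on $TV$. We take $I'$ normal in $W$, and small enough for the finitely many blocks under consideration.

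Since the action is continuous, Grothendieck's argument puts it in Weil–Deligne form. Thus $\Lambda[W]$ acts through a quotient $\mathcal W$, generated by $\Lambda[W/I']$ and an element $N$ with $wNw^{-1}=|w|N$ and $N^b=0$ for some large $b$. This action is functorial in $V$.

**3.4.2.** Let $\mathfrak s$ be a class of irreducible representations of $W/I'$ under unramified twists, say of dimension $g$. Their common restriction to $I$ is a sum of $f$ distinct irreducible representations. Choose a primitive idempotent $\epsilon=\epsilon_{\mathfrak s}\in\Lambda[I/I']$ attached to one of them.

By Clifford theory, the $\epsilon_{\mathfrak s}$ generate the unit two-sided ideal of $\mathcal W$, and $\epsilon_{\mathfrak s'}\mathcal W\epsilon_{\mathfrak s}=0$ for $\mathfrak s'\neq\mathfrak s$. Moreover $\epsilon\Lambda[W/I']\epsilon=\Lambda[X^{\pm1}]$, where $X$ is supported on the coset of the $f$-th power of geometric Frobenius. Therefore

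$$\epsilon\mathcal W\epsilon=\bigoplus_kN^k\Lambda[X^{\pm1}],\qquad XN=\lambda NX,\qquad\lambda=q^{-f}.$$

For $\tau\in\mathfrak s$, the element $X$ acts on the line $\epsilon\tau$ by a scalar $z(\tau)$, the *coordinate* of $\tau$. This identifies $\mathfrak s$ with $\mathbb G_m$, and $z(\tau(1))=\lambda z(\tau)$. Let $\delta_s(z)$ be the discrete series of $G_{sg}$ whose segment has length $s$ and bottom of coordinate $z$.

## 4. Cohomological realization of the correspondence

We keep the block, the generator $P$ and the algebra $A$ of 2.2.1, and we put $\mathbb E=\mathrm{End}(TP)$. This algebra receives commuting homomorphisms from $A$ and from $\mathcal W$. Fix a class $\mathfrak s$ and set

$$\mathbb E_s=\{\kappa\in\epsilon\mathbb E\epsilon:\ X\kappa=\lambda^{s-1}\kappa X\}.$$

This is an $A$-bimodule, on which we let $X$ act by right multiplication. It contains $N^{s-1}\epsilon$, which we abbreviate to $N^{s-1}$.

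### 4.1. Splitting the endomorphism algebra

Let $Y_s$ be the variety of pairs $(z,\mathfrak c)$, where $\mathfrak c$ is a cuspidal support for $G_{d-sg}$ whose union with the support of $\delta_s(z)$ belongs to our block. If nonempty, $Y_s$ is smooth, irreducible and finite over $\operatorname{Spec}\mathfrak Z$.

The map $\mathfrak Z[X^{\pm1}]\to\mathcal O(Y_s)$ sending $X$ to $z$ is surjective. Indeed, the monic polynomial whose roots are the coordinates of the $\mathfrak s$-part of $\mathfrak c$ is obtained from that of the whole support by dividing by $\prod_{k<s}(Z-\lambda^kz)$.

A general point of $Y_s$ defines an irreducible representation $\delta_s(z)\times\pi''$. Let $n_s$ be its dimension as an $A$-module.

**Proposition 4.1.1.**

1. *If $P'$ is a finitely generated projective object of another block, then $\mathrm{Hom}(TP,TP')=0$. Moreover $\epsilon_{\mathfrak s'}\mathbb E\epsilon_{\mathfrak s}=0$ for $\mathfrak s'\ne\mathfrak s$, and $\epsilon\mathbb E\epsilon=\bigoplus_{s\ge1}\mathbb E_s$.*
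2. *The two actions of $\mathfrak Z$ on $\mathbb E_s$ agree. They make $\mathbb E_s$ a finitely generated torsion-free $\mathcal O(Y_s)$-module of rank at most $n_s^2$.*
3. *If $d=sg$, then $\mathbb E_s/(X-z)\simeq\mathrm{End}(\delta_s(z))$ as $A$-bimodules, for every $z$.*

*Proof.* Let $P'$ be any finitely generated projective representation, and filter $TP'$ by the strata. By Lemmas 3.2.2 and 3.2.3, the graded pieces of $R\mathrm{Hom}(TP,TP')$ are

$$\big(\Gamma_h\otimes^L_{G_h}r_hP^*\big)\otimes^L_{J_h}\big(\Gamma_h\otimes^L_{G_h}r_hP'\big).$$

The functor $r_h$ preserves finitely generated projective objects. By Fact 3.3.1(1), both factors have finitely generated projective cohomology over $J_h$, in degrees $\ge0$. So each graded piece lies in degrees $\ge0$, and its $H^0$ is

$$B_h=\big(\Gamma^0_h\otimes_{G_h}r_hP^*\big)\otimes_{J_h}\big(\Gamma^0_h\otimes_{G_h}r_hP'\big).$$

It follows that $\mathrm{Hom}(TP,TP')$ has a filtration whose $h$-th graded piece embeds in $B_h$, with equality for $h=d$.

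Over each Bernstein component of $J_h$, the module $B_h$ is finitely generated and torsion-free. At a general point $\rho\boxtimes\pi''$ of the component, and at every point if $h=d$, the fibre of the Hecke algebra is a matrix algebra. So the fibre of $B_h$ can be computed on the two factors separately. With $\delta$, $\tau$, $s$ as in Fact 3.3.1 and $V=\delta\times\pi''$, Boyer's theorem and Frobenius reciprocity show that it is

$$\mathrm{Hom}_\Lambda\big(\mathrm{Hom}_G(P',V),\mathrm{Hom}_G(P,V)\big)\otimes\mathrm{Hom}_\Lambda\big(\tau,\tau(s-1)\big),$$

with the evident left and right actions.

By torsion-freeness, identities on $B_h$ can be checked on these fibres. This gives the two vanishing statements. For $P'=P$, it shows that $\epsilon B_h\epsilon$ is zero unless $h=sg$ for some $s$. In that case it is a torsion-free $\mathcal O(Y_s)$-module of rank $n_s^2$, on which $\mathfrak Z$ and $X$ act as stated, and on which $\kappa\mapsto X\kappa X^{-1}$ is the scalar $\lambda^{s-1}$.

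These scalars are distinct. Hence the filtration of $\epsilon\mathbb E\epsilon$ splits, and its graded piece of index $sg$ is $\mathbb E_s$. All the assertions follow. $\square$

### 4.2. The open stratum

**Proposition 4.2.1.** *Suppose $d=sg$. The map $A[X^{\pm1}]\to\mathbb E_s$, $u\mapsto N^{s-1}u$, is surjective. Its kernel consists of the $u$ such that $u(z)$ kills $\delta_s(z)$ for every $z$.*

*Proof.* We may assume that the block contains the $\delta_s(z)$. By Proposition 4.1.1, $\mathbb E_s$ is free over $\Lambda[X^{\pm1}]$ with fibres $\mathrm{End}(\delta_s(z))$. The image of $N^{s-1}$ in a fibre commutes with $A$, so it is a scalar. Both assertions follow if this scalar never vanishes.

Fix $z$ and a nonzero map $\varphi:P\to\delta=\delta_s(z)$. The sum of the coordinates of the cuspidal support is an element of $\mathfrak Z$ which acts on $\mathbb E_s$ as $(1+\dots+\lambda^{s-1})X$. Hence $T(\varphi)\circ\kappa=0$ for every $\kappa\in\mathbb E_s(X-z)$. It suffices to prove that $T(\varphi)\circ N^{s-1}\ne0$.

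The nonzero stalks of $T\delta$ have index $h=s'g$ with $s'\le s$. For such $h$ we have $r_h\delta=\delta'\boxtimes\delta''$, where $\delta'$ is the top piece of length $s'$. Dat's theorem gives

$$i_h^*T\delta\simeq(\rho'\boxtimes\delta'')\otimes\sigma(\delta'),$$

where $\rho'$ is the transfer of $\delta'$. In particular $X$ satisfies a polynomial equation on $\epsilon T\delta$. Let $E_0$ and $E_1$ be the summands for the generalized eigenvalues $z$ and $\lambda^{s-1}z$. No proper top piece contains the bottom of the segment, so $E_0\simeq i_{d!}\rho$, where $\rho$ is the transfer of $\delta$.

We first show that the composite $\psi:TP\to T\delta\to E_0$ is nonzero. The projection $T\delta\to E_0$ is adjoint to a nonzero map $\delta\to T'E_0$. By Lemma 3.2.3 and Fact 3.3.1(1), $T'E_0$ lies in degrees $\ge0$. So $\delta$ injects into $H^0(T'E_0)$, and the composite with $\varphi$ is nonzero. This composite is the adjoint of $\psi$.

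By Dat's theorem again, $N^{s-1}:E_0\to E_1$ is an isomorphism on the open stratum. The stalks of its cone $B$ are therefore sums of representations $\rho'\boxtimes\delta''$ with $s'<s$. By Lemma 3.2.3 and Fact 3.3.1(2), the space $\mathrm{Hom}(TP,B[-1])\epsilon$ is finite dimensional, and the eigenvalues of $X$ on it are of the form $\lambda^kz$ with $k\ge1$.

But $\psi$ is killed by a power of $X-z$. So it does not come from $\mathrm{Hom}(TP,B[-1])$, and $N^{s-1}\psi\neq0$. This is the $E_1$-component of $T(\varphi)\circ N^{s-1}$. $\square$

### 4.3. Evaluation on standard families

**4.3.1.** Let $d$ be arbitrary again, let $h=sg$, and let $\kappa\in\mathbb E_s$. By Lemma 3.2.2, $\mathrm{CT}_h(\kappa)$ is an endomorphism of $T_hr_hP$. The representation $r_hP$ is a summand of an exterior product $P_1\boxtimes P_2$ of finitely generated projective representations. The Künneth formula [FS, VII.7] gives

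$$\mathrm{End}(T_hP_1\boxtimes P_2)=\mathrm{End}(T_hP_1)\otimes\mathrm{End}(P_2).$$

So Proposition 4.2.1, applied to $G_h$, gives $\mathrm{CT}_h(\kappa)=N^{s-1}u$ for some $u\in\mathrm{End}(r_hP)[X^{\pm1}]$.

Let $R$ be a commutative $\Lambda$-algebra. Let $\delta$ be a twist of $\delta_s(1)$ by an unramified character with values in $R^\times$, and let $z\in R^\times$ be its coordinate. Let $\pi''$ be a smooth $R[G_{d-h}]$-module. We define $\langle\kappa\rangle$ to be the action of $u(z)$ on

$$\mathrm{Hom}_{M_h}(r_hP,\delta\boxtimes\pi'')=\mathrm{Hom}_G(P,\delta\times\pi'').$$

This does not depend on $u$, because the kernel in Proposition 4.2.1 kills every fibre of the universal twist, and hence the universal twist itself. The construction commutes with extension of scalars and with isomorphisms of $(\delta,\pi'')$. Since $\mathrm{CT}_h$ is a functor, we have, for $a,a'\in A$,

$$\langle N^{s-1}\rangle=1,\qquad\langle a\kappa a'\rangle=a\langle\kappa\rangle a',\qquad\langle\kappa X\rangle=z\langle\kappa\rangle.$$

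**4.3.2.** Now fix $\mathfrak m$ and a multisegment $m$, as in 2.2.1. Consider the pairs $(a,k)$ such that $\Delta_a$ lies in the class $\mathfrak s$, has length $s_a\ge s$, and $0\le k\le s_a-s$. They index the subsegments of length $s$ of the segments of $m$ in this class. If $z_a\in R_m^\times$ is the coordinate of $\tilde\delta_a$, put

$$F_{s,m}=\prod_{(a,k)}(X-\lambda^kz_a)\in R_m^{\mathfrak S_m}[X].$$

Its roots are distinct.

Over $L_m$ we have $V_m\simeq\tilde\delta_a\times\pi''$, where $\pi''$ is the product of the other factors. This isomorphism is unique up to a scalar. For $\kappa\in\mathbb E_s$, the element $N^{s_a-s-k}\kappa N^k$ lies in $\mathbb E_{s_a}$. It therefore defines an operator

$$\kappa_{a,k}=\langle N^{s_a-s-k}\kappa N^k\rangle\in\mathrm{End}(V_m).$$

Let $\kappa_m\in\mathrm{End}(V_m)[X]/(F_{s,m})$ be the element with value $\kappa_{a,k}$ at $X=\lambda^kz_a$.

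The map $\kappa\mapsto\kappa_m$ is a homomorphism of $A$-bimodules. It is $X$-linear because $XN^k=\lambda^kN^kX$, and it sends $N^{s-1}$ to $1$. It extends to $\hat{\mathbb E}_s=\mathbb E_s\otimes_{\mathfrak Z}\hat{\mathfrak Z}$. By the naturality in 4.3.1, we have $w(\kappa_{a,k})=\kappa_{w(a),k}$ for $w\in\mathfrak S_m$. So $\kappa_m$ is $\mathfrak S_m$-invariant.

**Lemma 4.3.3.**

1. *An element $\kappa\in\hat{\mathbb E}_s$ with $\kappa_m=0$ for all $m$ is zero.*
2. *$e\hat{\mathbb E}_se=N^{s-1}e\,\hat{\mathfrak Z}[X^{\pm1}]$.*

*Proof.* The module $\hat{\mathbb E}_s$ is the product of its completions $\hat{\mathbb E}_{s,y}$ at the points $y\in Y_s$ above $\mathfrak m$. Each is torsion-free of rank at most $n_s^2$ over the regular local ring $\hat{\mathcal O}_y$.

Let $m$ consist of the segment $\Delta_a$ of length $s$ marked by $y$, together with segments of length one. The family $\tilde\delta_a\times\pi''$ over $R_m$ defines a finite injection $\hat{\mathcal O}_y\to R_m$. The map $\kappa\mapsto\kappa_{a,0}=\langle\kappa\rangle$ is $\mathcal O(Y_s)$-linear, so it factors through $\hat{\mathbb E}_{s,y}$. The induced map

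$$\hat{\mathbb E}_{s,y}\otimes_{\hat{\mathcal O}_y}L_m\to\mathrm{End}(V_m)$$

is surjective, since its image contains that of $\hat A$. The target has dimension $n_s^2$, so the map is bijective. This proves (1).

It also shows that $e\hat{\mathbb E}_{s,y}e$ has rank one. The operators $\langle\kappa\rangle$ are defined over $R_m$, so this module embeds in $R_m$, with $N^{s-1}e$ going to $1$. Its image lies in $R_m\cap\mathrm{Frac}(\hat{\mathcal O}_y)$, which equals $\hat{\mathcal O}_y$ by normality. Since $\mathfrak Z[X^{\pm1}]$ surjects onto $\mathcal O(Y_s)$, (2) follows. $\square$

### 4.4. Generators and relations

**Theorem 4.4.1.** *For every $s$, the map $A[X^{\pm1}]\to\mathbb E_s$, $u\mapsto N^{s-1}u$, is surjective.*

*Proof.* Since $\mathbb E_s$ is finite over $\mathfrak Z$, we may complete at $\mathfrak m$. Refine $\preceq$ to a total order. Let $\kappa\in\hat{\mathbb E}_s$, and suppose that $\kappa_{m'}=0$ for all $m'>m$. We shall find $u\in\hat A[X]$ such that $(\kappa-N^{s-1}u)_{m'}=0$ for all $m'\ge m$. By descending induction and Lemma 4.3.3(1), this proves the theorem.

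Let $a,a'\in\hat A$. By Lemma 4.3.3(2),

$$ea\kappa a'e=N^{s-1}e\,v\quad\text{for some }v\in\hat{\mathfrak Z}[X^{\pm1}].$$

We claim that the image of $v$ in $R_m[X]/(F_{s,m})$ is divisible by $c_m$.

Let $\Delta_i,\Delta_j$ be linked, and let $m^+>m$ be obtained by replacing them with their union and their intersection. We have $\kappa_{m^+}=0$, and $e$ does not kill $V_{m^+}$. So the monic polynomial $F_{s,m^+}$ divides $v$ in $R_{m^+}[X^{\pm1}]$.

Send the variables of the union and of the intersection to $t_i$, and keep the other variables. This defines a map $R_{m^+}\to R_m/(t_i-t_j)$. It is a map of $\hat{\mathfrak Z}$-algebras, because the two families then have the same cuspidal support.

A segment contained in one of $\Delta_i,\Delta_j$ is contained in their union. A segment contained in both is also contained in their intersection. Hence $F_{s,m}$ divides the image of $F_{s,m^+}$ modulo $t_i-t_j$, and $v$ vanishes in $R_m[X]/(F_{s,m},t_i-t_j)$. The module $R_m[X]/(F_{s,m})$ is free over the factorial ring $R_m$, and the factors of $c_m$ are distinct primes. The claim follows.

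Write $\kappa_m=\sum_{k<\deg F_{s,m}}\theta_kX^k$. Each $\theta_k$ is $\mathfrak S_m$-invariant, and the claim says that $ea\theta_ka'e\in c_mR_me$ for all $a,a'$. By Proposition 2.3.3, $\theta_k$ is the image of some $u_k\in\hat Ae_m\hat A$. The idempotent $e_m$ kills $V_{m'}$ for $m'>m$, by Fact 2.1.3(2). So $u=\sum u_kX^k$ has the required property. $\square$

Let $\mathcal J_s$ be the kernel in Theorem 4.4.1; it is a two-sided ideal of $A[X^{\pm1}]$. For $\pi=\pi_m$ and a segment $\Delta$, let $\nu_\pi(\Delta)$ be the number of segments of $m$ that contain $\Delta$. The reduction of $F_{s,m}$ modulo the maximal ideal is

$$F_{s,\pi}=\prod_{\tau\in\mathfrak s}\big(X-z(\tau)\big)^{\nu_\pi(\{\tau,\dots,\tau(s-1)\})}.$$

**Proposition 4.4.2.** *The image of $\mathcal J_s$ in $\mathrm{End}(\pi)[X^{\pm1}]$ is the ideal generated by $F_{s,\pi}$.*

*Proof.* The image is a two-sided ideal, so it is generated by some $F\in\Lambda[X^{\pm1}]$. We may compute it after completion at $\mathfrak m$.

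If $u\in\hat{\mathcal J}_s$, then $(N^{s-1}u)_m=0$. So $F_{s,m}$ divides the image of $u$ in $\mathrm{End}_{R_m}(S_m)[X^{\pm1}]$. Reducing to $\bar S_m$ and passing to its quotient $\pi$, we find that $F_{s,\pi}$ divides $F$.

Conversely, fix $\tau\in\mathfrak s$. Let $m_1$ consist of the segments of $m$ on the line of $\tau$ whose top is strictly below $\tau(s-1)$, and let $m_2$ consist of all the others. Then $\pi$ embeds in $\bar C_{m_1}\times\bar C_{m_2}$. Let $M$ be the corresponding Levi subgroup, and let $\mathfrak n$ be the cuspidal support of $\bar C_{m_1}\boxtimes\bar C_{m_2}$. For $i=1,2$, let $\chi_i\in\hat{\mathfrak Z}_{\mathfrak n}[X]$ be the monic polynomial whose roots are the coordinates of the $\mathfrak s$-part of the support on the $i$-th block. Put

$$y(X)=\chi_1(\lambda^{s-1}X)\,\chi_2(X).$$

Take any multisegment $m'$ and any root $\zeta$ of $F_{s,m'}$. This root marks a subsegment of length $s$. In every cutting for $M$, either the top of this subsegment goes to the first block, or its bottom goes to the second. So $y(\zeta)$ kills every term of $r_MV_{m'}$. These terms have distinct central characters, because the $t_a$ are independent. Hence $r_MV_{m'}$ is their direct sum and is killed by $y(\zeta)$.

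By Lemmas 2.3.1(2) and 4.3.3(1), the polynomial $\gamma(y)$ lies in $\hat{\mathcal J}_s$. By Lemma 2.3.1(1), $F$ divides $y\bmod\mathfrak n$.

The order of $y\bmod\mathfrak n$ at $z(\tau)$ is the multiplicity of $\tau(s-1)$ in $m_1$ plus the multiplicity of $\tau$ in $m_2$. The first is zero and the second is $\nu_\pi(\{\tau,\dots,\tau(s-1)\})$. As $\tau$ is arbitrary, $F$ divides $F_{s,\pi}$. $\square$

### 4.5. Proof of Theorems A and B

**4.5.1.** *Proof of Theorem B.* By (3.1.1) and Proposition 4.1.1(1), we may work block by block, with the map $A\otimes\mathcal W\to\mathbb E$. The representation $\pi^\vee$ corresponds to the left $A$-module $\pi^*$ dual to $\pi$.

Since the $\epsilon_{\mathfrak s}$ generate the unit ideal, surjectivity and equality of two-sided ideals can be checked after multiplying by them on both sides. Surjectivity then follows from Proposition 4.1.1(1) and Theorem 4.4.1.

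Two-sided ideals of $A\otimes\epsilon\mathcal W\epsilon$ are stable under conjugation by $X$, so they are graded by the powers of $N$. Since $X$ is semisimple on $\epsilon\sigma(\pi)$, an element $N^{s-1}u$ kills $\pi^*\otimes\sigma(\pi)$ if and only if $u(z)$ kills $\pi$ for every root $z$ of $F_{s,\pi}$. This holds for $u\in\mathcal J_s$ by Proposition 4.4.2.

Conversely, suppose that it holds for every $\pi$. For a given $m$, apply it to the irreducible products of unramified twists of the $\delta_a$. These twists are Zariski dense, so $u(\zeta)$ kills $V_m$ for every root $\zeta$ of $F_{s,m}$. By Lemma 4.3.3(1), $N^{s-1}u$ vanishes in every completion of $\mathbb E_s$. Hence $u\in\mathcal J_s$. $\square$

**4.5.2.** *Proof of Theorem A.* We have $\mathcal A(\pi)=\pi\otimes_A\mathbb E\otimes_A\pi^*$. By Theorem B, this is a quotient algebra of $\mathcal W$, on which $W\times W$ acts by left and right multiplication. Proposition 4.4.2 gives

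$$\epsilon\mathcal A(\pi)\epsilon=\bigoplus_{s\ge1}N^{s-1}\,\Lambda[X]/(F_{s,\pi}).$$

Decompose according to the roots. For $\Delta=\{\tau,\dots,\tau(k)\}$, use the variable $x=X/z(\tau)-1$. We obtain

$$\epsilon\mathcal A(\pi)\epsilon=\bigoplus_\Delta\mathcal A_\Delta,\qquad\mathcal A_\Delta=N^k\,\Lambda[x]/(x^{\nu_\pi(\Delta)}).\tag{4.5.3}$$

On $\mathcal A_\Delta$, left and right multiplication by $X$ have the single eigenvalues $z(\tau(k))$ and $z(\tau)$. Left multiplication by $N$ extends $\Delta$ by one step at the top, and right multiplication extends it by one step at the bottom. Since $XN=\lambda NX$, both maps are the natural projections of truncated polynomial rings in $x$.

This proves (2), because $\nu_\pi(\Delta)$ is the multiplicity of $\tau(k)$ in $N^k\sigma(\pi)$.

Let $\epsilon_\tau$ be the unit of $\mathcal A_{\{\tau\}}$. If it is nonzero, $\mathcal A(\pi)\epsilon_\tau$ is the projective cover of the simple module $\tau$. So as a left module,

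$$\mathcal A(\pi)\simeq\bigoplus_\tau\big(\mathcal A(\pi)\epsilon_\tau\big)^{\oplus\dim\tau}.$$

The space $\epsilon\mathcal A(\pi)\epsilon_\tau$ is the sum of the $\mathcal A_\Delta$ with bottom $\tau$, and $N$ maps each of them onto the next. Hence the Frobenius-semisimplification of $\mathcal A(\pi)\epsilon_\tau$ is a sum of indecomposable representations with cosocle $\tau$, of which exactly $\nu_\pi(\{\tau,\dots,\tau(k)\})$ have length greater than $k$. It is therefore the sum of those $N^j\sigma_a$ whose cosocle is $\tau$. Summing over $\tau$ gives (1).

For (3), note that the Frobenius-semisimplification for $W\times W$ is determined by the diagram formed by the $\mathcal A_\Delta$ and the two multiplications by $N$. List the segments of $\pi$ by decreasing length, and let $j_a$ be the number of earlier segments containing $\Delta_a$. By hypothesis, the segments containing a given $\Delta$ form a chain, so their numbers $j_a$ are $0,\dots,\nu_\pi(\Delta)-1$.

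The diagram is therefore the direct sum, over $a$, of the subdiagrams spanned by the monomials $x^{j_a}\in\mathcal A_\Delta$ with $\Delta\subset\Delta_a$. In the $a$-th summand, the kernel of right multiplication by $N$ is indexed by the $\Delta$ having the same bottom $\tau_a$ as $\Delta_a$. It corresponds to $\sigma_a\boxtimes\tau_a^\vee$. This proves (3). $\square$

## 5. Complements

### 5.1. Examples

If $\pi$ is supercuspidal, then $\mathcal A(\pi)=\sigma(\pi)\boxtimes\sigma(\pi)^\vee$. If $\pi$ is a discrete series, then $\mathcal A(\pi)$ is the block triangular algebra generated by $W$ in $\mathrm{End}(\sigma(\pi))$. This is the algebra that describes the endomorphisms of the cohomology complex in [Da, §1.2].

For $d=2$ and $\pi=\chi\times\chi$, formula (4.5.3) gives $\mathcal A(\pi)=\Lambda[x]/(x^2)$. Frobenius does not act semisimply there, so the Frobenius-semisimplification in Theorem A is needed.

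For $d=4$ and the unramified multisegment $[0,1]+[1,2]$, the left-hand side of Theorem A(3) is the parameter of $[0,1]+[1]+[2]$. The hypothesis of (3) therefore cannot be dropped. In such cases $\sigma(\pi)$ is read off from (1) or (2).

### 5.2. One copy of $G$ is not enough

**Proposition 5.2.1.** *Let $d\ge2$. There is no object $C\in D(G)$ with an action of $W$, and with compact component in the Iwahori block, such that $\mathcal H^*R\mathrm{Hom}_G(C,\pi)\simeq\sigma(\pi)$ for every irreducible $\pi$.*

*Proof.* Suppose that $C$ exists. For $z\in(\Lambda^\times)^d$, let $I_z$ be the unramified principal series with parameter $z$. Let $\theta_n(z)$ be the alternating trace of the $n$-th power of Frobenius on $\mathrm{Ext}^*(C,I_z)$. The Iwahori component of $C$ is a bounded complex of finitely generated projective representations, so $\theta_n$ is a regular function of $z$.

If the $z_i$ are distinct and $I_z$ is irreducible, the hypothesis gives signs, independent of $n$, such that $\theta_n(z)=\sum_i\pm z_i^n$. One choice of signs occurs on a Zariski dense set, so the formula holds with these signs for all $z$.

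Now choose $z$ with distinct coordinates such that $I_z$ has length two. Each of the two constituents contributes a sum $\sum_i\pm z_i^n$, so the coefficient of each $z_i^n$ is even. This contradicts the linear independence of the sequences $(z_i^n)_{n\ge0}$. $\square$
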